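\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
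\DeclareMathOperator{\Var}{Var}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Smoothness and moderate deviations of the integrated density of states for continuum random Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the integrated density of states of an alloy-type random Schr\"odinger operator on $\R^d$, $d\ge2$, is infinitely differentiable, and that the eigenvalue counting function satisfies a central limit theorem and a moderate deviation principle on all moderate scales. These results hold at every energy, without localization and without a covering condition. The single-site law need only dominate a multiple of Lebesgue measure on some interval, so it may have atoms. For single-site densities of bounded variation, smoothness is also proved in a magnetic field, which covers the random Landau Hamiltonian.
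\end{abstract}

\section{Introduction}

Random Schr\"odinger operators describe an electron in a disordered solid. The standard continuum example is the alloy-type operator
\[
H=(-i\nabla-A)^2+V_0+\sum_{j\in\Z^d}\omega_j\,u(\cdot-j)
\]
on $L^2(\R^d)$, where $u\ge0$ and the couplings $\omega_j$ are independent with law $\mu$. The number $N_n(E)$ of eigenvalues up to $E$ in a box of side $n$ obeys a law of large numbers, $n^{-d}N_n(E)\to N(E)$. The limit is the integrated density of states (IDS); see the survey \cite{KM}. Two basic questions are how regular $N$ is and how $N_n(E)$ fluctuates.

Continuity of $N$ has been studied extensively since the work of Wegner \cite{We}. Combes, Hislop and Klopp \cite{CHK} bounded the local modulus of continuity of $N$ by that of $\mu$. Thus $N$ is locally Lipschitz if $\mu$ has a bounded density. If $\mu$ has an atom, their bound says nothing. In that case one has the log-H\"older continuity of Bourgain and Klein \cite{BKl}, which requires $d\le3$.

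Much less is known beyond Lipschitz continuity. On the lattice, smoothness holds in one dimension \cite{ST}, at strong disorder \cite{CFS,BCKP,DFS}, and for Cauchy disorder \cite{Ll}. In the continuum with $d\ge2$, the first such result is due to Dolai, Krishna and Mallick \cite{DKM}. They show that $N$ is almost as smooth as the density of $\mu$, provided that the energy lies in the region of localization and that the functions $u(\cdot-j)$ form a partition of unity. They leave open whether this covering condition can be relaxed. As for fluctuations, Reznikova \cite{Re} proved a central limit theorem (CLT) for $N_n(E)$ in one dimension. The multidimensional results known to us, such as \cite{GW}, concern smooth functions of the eigenvalues.

We answer both questions at all energies and in all dimensions $d\ge2$. Suppose that $A=0$ and that $\mu$ dominates a multiple of Lebesgue measure on some interval. The rest of $\mu$ is arbitrary, and the support of $u$ may be small. We show that $N\in C^\infty(\R)$ (Theorem~\ref{thm:smooth}). We also show that $N_n(E)$ satisfies a CLT, and a moderate deviation principle (MDP) with quadratic rate function on every scale between $n^{d/2}$ and $n^d$ (Corollary~\ref{cor:mdp}). If $\mu$ has a density of bounded variation, smoothness persists in a magnetic field.

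The main obstacle is that, without localization, the resolvent need not decay uniformly up to the real axis. The decay has to come from cancellations in its average. To produce them, we extract from the couplings independent variables that shift the potential on whole blocks and have truncated Cauchy laws. As in Lloyd's model \cite{Ll}, an exact Cauchy variable acts as an absorbing potential. The truncation leaves a correction with complex weights, which we encode in an auxiliary Hilbert space, in the spirit of the augmented space of Mookerjee \cite{Mo}. We give this space a metric that depends on the position. The correction is then harmful only near the boundary of its block, where the absorption of overlapping blocks dominates it. Quantitative unique continuation, brought into this subject by Bourgain and Kenig \cite{BK}, transfers the absorption to the places that the shifts do not reach.

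A second obstacle is that a single coupling is a perturbation of infinite rank, so its effect on $N_n(E)$ has no obvious bound. Averaged bounds on this spectral shift appear in \cite{AENSS,HKNSV,Ge}. We need a second moment bound that is uniform in the distant couplings, and we derive it from our resolvent estimates. We then compute the logarithmic moment generating function by combining the resampling identity of Chatterjee \cite{Ch} with a stabilization property, similar to that of Penrose and Yukich \cite{PY}, which holds after averaging over a sparse sublattice.

Several earlier works treat magnetic fields. For the Landau Hamiltonian, Lipschitz continuity is studied in \cite{CHK}, strong-field expansions in \cite{Wa}, and exactly solvable models in the lowest Landau level in \cite{BGI}. We know of no previous proof that the density of states of these alloy-type operators is continuous at all energies, with or without a field. For laws with atoms, even H\"older continuity of $N$ at all energies appears to be new.

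Section~\ref{sec:model} contains the model, the results and two applications. Smoothness is proved in Section~\ref{sec:smooth} and the limit theorems in Section~\ref{sec:mdp}. Appendix~\ref{sec:tools} contains two deterministic estimates.

\section{Model and main results}\label{sec:model}

\subsection{Model}
Let $d\ge2$, $D=-i\nabla-A$, $u_j=u(\cdot-j)$ and $H=D^2+V_0+\sum_{j\in\Z^d}\omega_ju_j$. We always assume the following.
\begin{description}
\item[{\rm(H1)}] $A\in C^1(\R^d;\R^d)$ has a $\Z^d$-periodic Jacobian, and $V_0$ is real, bounded and $\Z^d$-periodic.
\item[{\rm(H2)}] $u$ is bounded with compact support, and $u\ge c_0\one_{B(0,\delta_0)}$ for some $c_0>0$ and $\delta_0\in(0,1/2)$.
\item[{\rm(H3)}] The $\omega_j$ are independent with a common compactly supported law $\mu$.
\end{description}
We consider two alternative conditions on the disorder.
\begin{description}
\item[{\rm(D1)}] $A=0$, and $\mu$ dominates a positive multiple of Lebesgue measure on a nondegenerate interval.
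\item[{\rm(D2)}] $\mu$ has a density of bounded variation.
\end{description}
For $a\in\Z^d$, let $\chi_a$ be the indicator of $a+[0,1)^d$. The IDS is
\[
N(E)=\E\tr\big(\chi_0\one_{(-\infty,E]}(H)\chi_0\big).
\]

\subsection{Main result: smoothness}

\begin{theorem}[Averaged resolvent]\label{thm:res}
Assume \textup{(D1)} or \textup{(D2)}. For all integers $k,p\ge1$ and every bounded interval $I$, there is $C$ such that
\[
\big\|\chi_a\,\E[(H-z)^{-k}]\,\chi_b\big\|\le C(1+|a-b|)^{-p}
\]
for all $a,b\in\Z^d$, $\Re z\in I$ and $0<|\Im z|\le1$.
\end{theorem}

\begin{theorem}[Smoothness of the IDS]\label{thm:smooth}
Assume \textup{(D1)} or \textup{(D2)}. Then $N\in C^\infty(\R)$.
\end{theorem}

\subsection{Main result: moderate deviation principle}
Assume (D1). Let $H_n$ be the corresponding operator on the torus $\R^d/n\Z^d$, with couplings indexed by $\Lambda_n=\Z^d\cap(-n/2,n/2]^d$. Let $N_n(E)$ be its number of eigenvalues in $(-\infty,E]$, and put $\overline{N}_n(E)=N_n(E)-\E N_n(E)$.

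\begin{theorem}[Exponential moments]\label{thm:mgf}
Assume \textup{(D1)}. For every $E\in\R$ there is $\sigma^2(E)\in[0,\infty)$ such that, whenever $\theta_n\to0$ and $\theta_n\ge n^{-d/2}$,
\begin{equation}\label{eq:mgf}
\lim_{n\to\infty}\frac1{\theta_n^2n^d}\log\E\exp\big(\lambda\theta_n\overline{N}_n(E)\big)=\frac{\lambda^2\sigma^2(E)}2,\qquad\lambda\in\R.
\end{equation}
If $N'(E)>0$, then $\sigma^2(E)>0$.
\end{theorem}

Taking $\theta_n=n^{-d/2}$ gives part (i) of the next statement. Taking $\theta_n=b_n/n^d$ and applying the G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ} gives part (ii).

\begin{corollary}[CLT and MDP]\label{cor:mdp}
Assume \textup{(D1)} and let $E\in\R$.

\textup{(i)} $n^{-d/2}\overline{N}_n(E)$ converges in law, with all moments, to a centered Gaussian of variance $\sigma^2(E)$.

\textup{(ii)} If $b_n/n^{d/2}\to\infty$ and $b_n/n^d\to0$, then $b_n^{-1}\overline{N}_n(E)$ satisfies the large deviation principle with speed $b_n^2/n^d$ and rate function $x^2/(2\sigma^2(E))$. If $\sigma^2(E)=0$, the rate function is $0$ at $x=0$ and $\infty$ elsewhere.
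\end{corollary}

\subsection{Applications}

\begin{example}[Dilute alloys]
Let $A=0$. Let each site be empty with probability $1-q$, and otherwise carry an impurity whose strength is uniform on $[1,2]$. Then (D1) holds for every $q>0$. Hence $N$ is smooth and Corollary~\ref{cor:mdp} applies, although $\mu$ has an atom of mass $1-q$.
\end{example}

\begin{example}[Random Landau Hamiltonian]
Let $d=2$, $V_0=0$ and $A=\frac{B_0}2(-x_2,x_1)$ with $B_0>0$. Let $\mu$ be uniform on an interval. Then (D2) holds, so the density of states is smooth on $\R$, including at the Landau levels. There is no condition on the flux or on the strength of the disorder.
\end{example}

\begin{remark}
The condition $A=0$ cannot be dropped from (D1). In the Landau model, let $\supp\mu\subset[0,1]$ and $\mu(\{0\})>0$. Then $N=0$ below $B_0$. With probability at least $e^{-Cr^2}$, the potential vanishes on a given square of side $r$. A truncation of $e^{-B_0|x|^2/4}$ then gives a Dirichlet eigenvalue below $B_0+e^{-cr^2}$. By Dirichlet bracketing, $N(B_0+x)\ge x^{C}$ for small $x>0$. So $N$ is not smooth at $B_0$; compare \cite{BGI}. Our results do not cover purely singular laws such as the Bernoulli law.
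\end{remark}

\subsection{General notation}
We write $B(x,r)$ for a Euclidean ball, $U^{(w)}$ for the closed Euclidean $w$-neighborhood of $U$, and $|a|$ for the maximum norm of a lattice point. Inner products are linear in the second argument. The constants $C,c>0$ may differ between occurrences. For a bounded, compactly supported $\phi$, we write $\tr(\phi f(H))$ for $\tr(\phi\,\zeta f(H)\zeta)$, where $\zeta\in C_c^\infty$ equals $1$ on $\supp\phi$.

We use three standard estimates. They hold on $\R^d$ and on large tori, uniformly over potentials with a given bound. The first two are the Combes--Thomas estimate and a consequence of the diamagnetic heat kernel bound: for a bounded interval $I$, $\Re z\in I$ and $\eta=|\Im z|\in(0,1]$,
\begin{equation}\label{eq:standard}
\|\chi_a(H-z)^{-k}\chi_b\|\le C\eta^{-k}e^{-c\eta|a-b|},\qquad \|\chi_a\one_I(H)\|_{\mathrm{HS}}\le C.
\end{equation}
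The third is Caccioppoli's inequality: if $|D^2\Psi|\le K_0|\Psi|+g$ and $0\le\zeta\le1$ has compact support, then
\begin{equation}\label{eq:cacc}
\int\zeta^2|D\Psi|^2\le C(K_0,\|\nabla\zeta\|_\infty)\int_{\supp\zeta}(|\Psi|^2+g^2).
\end{equation}

\section{Proof of the smoothness}\label{sec:smooth}

For use in Section~\ref{sec:mdp}, we average only over the couplings in a box. In this section,
\begin{equation}\label{eq:setting}
H=D^2+V+\sum_{|j|\le R_0}\omega_ju_j,
\end{equation}
where $V$ is any deterministic real potential with $\|V\|_\infty\le C_0$. The underlying space $X$ is $\R^d$ or, if $A=0$, a torus of any side at least $4R_0$. The operators of Section~\ref{sec:model} take this form after conditioning on the remaining couplings.

Fix $k\ge1$, $0<\delta<\epsilon<1$ and a bounded interval $I$. Let
\[
z=E-i\eta,\quad E\in I,\qquad R_0\ge\eta^{-\epsilon},\qquad L=\log(1/\eta),\qquad G=(H-z)^{-1}.
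\]
All estimates are for sufficiently small $\eta>0$. They are uniform in $E$, $V$, $X$, $R_0$ and the lattice points involved. For $\mathbf a=(a_0,\dots,a_k)$, put
\[
\Pi_{\mathbf a}=\chi_{a_0}G\chi_{a_1}\cdots G\chi_{a_k}.
\]

\begin{lemma}\label{lem:short}
If $|a_i|\le3R_0/4$ for all $i$, then $\|\E\Pi_{\mathbf a}\|\le\eta^{-\delta}$.
\end{lemma}

\begin{lemma}\label{lem:long}
Fix $K>0$. If $|a_{i-1}|\le3R_0/4$ and $|a_i-a_{i-1}|\ge\eta^{-\delta}$ for some $i$, then $\|\E\Pi_{\mathbf a}\|\le\eta^K$.
\end{lemma}

These lemmas are proved in the two subsections below. They depend on $A$ only through $\|\nabla A\|_\infty$, so the box in \eqref{eq:setting} may be centered at any lattice point. We first draw their consequences.

\begin{proposition}\label{prop:main}
\textup{(i)} If $|a|\le R_0/2$, then $\|\chi_a\E[G^k]\chi_b\|\le\eta^{-1/2}$ for all $b$.

\textup{(ii)} Let $\phi$ be bounded with compact support, $g\in C_c^\infty(\R)$ and $p\ge1$. Then, for large $R_0$,
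\[
\big|\E\tr\big(\phi\,g(H)e^{itH}\big)\big|\le C(1+|t|)^{-p}\qquad\text{for }|t|\le R_0^{1/\epsilon}.
\]
\end{proposition}

\begin{proof}
(i) Sum $\Pi_{\mathbf a}$ over $a_1,\dots,a_{k-1}$, with $a_0=a$ and $a_k=b$. By \eqref{eq:standard}, the chains with a step longer than $\eta^{-2}$ contribute $O(1)$. At most $C\eta^{-2dk}$ chains remain. If such a chain has a step of length at least $\eta^{-\delta}$, apply Lemma~\ref{lem:long} with $K=2dk$ to the first such step. These chains also contribute $O(1)$. Lemma~\ref{lem:short} bounds the contribution of the others by $C\eta^{-\delta(dk+1)}$. Now take $\delta$ small.

(ii) By \eqref{eq:standard} and conjugation, we may assume that $t$ is large and positive. Put $\eta=1/t$. Let $\tilde g$ be a compactly supported almost analytic extension of $g$. The Cauchy--Pompeiu formula gives
\[
g(H)e^{itH}=\frac1{2\pi i}\int_{\Im z=-\eta}\tilde g(z)e^{itz}(z-H)^{-1}dz-\frac1\pi\int_{\Im z>-\eta}\bar\partial\tilde g(z)e^{itz}(z-H)^{-1}d^2z.
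\]
The second term is $O(t^{-K})$ in norm for every $K$, because $|\bar\partial\tilde g(z)|\le C_K|\Im z|^K$. In the first term, integrate $e^{itz}$ by parts $K+1$ times and use (i). For fixed $\zeta\in C_c^\infty$, this gives $\|\E[\zeta g(H)e^{itH}\zeta]\|\le C_Kt^{-K}$.

Let $\mathsf P_J$ project onto the first $J$ Dirichlet eigenfunctions of $-\Delta$ in a cube containing $\supp\zeta$. By \eqref{eq:standard} and \eqref{eq:cacc}, the operator $\nabla\circ\zeta\one_I(H)$ has bounded Hilbert--Schmidt norm. Hence $\|(1-\mathsf P_J)\zeta\one_I(H)\|_{\mathrm{HS}}\le CJ^{-1/d}$. For $f$ supported in $I$, we obtain the trace norm bound
\begin{equation}\label{eq:tail}
\|(1-\mathsf P_J)\zeta f(H)\zeta\|_1\le CJ^{-1/d}\|f\|_\infty.
\end{equation}
The quantity in (ii) is therefore at most $C_KJt^{-K}+CJ^{-1/d}$. Take $J=\lceil t^{dp}\rceil$ and $K$ large.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:res} and~\ref{thm:smooth}]
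On $\R^d$ we may take $R_0$ as large as we like. By Proposition~\ref{prop:main}(ii) with $\phi=\chi_0$, the measure $g\,dN$ has a rapidly decreasing Fourier transform for every $g\in C_c^\infty$. This proves Theorem~\ref{thm:smooth}.

Let $F_k(z)=\chi_a\E[(H-z)^{-k}]\chi_b$. By taking adjoints, it suffices to treat $\Im z<0$. Since $F_k'=kF_{k+1}=O(\eta^{-1/2})$, integration in $\eta$ shows that every $F_k$ is uniformly bounded. For $a\ne b$, put $\eta_0=|a-b|^{-1/2}$. If $\eta\ge\eta_0$, then \eqref{eq:standard} shows that every $F_k$ decays faster than any power of $|a-b|$. If $\eta<\eta_0$, use this fact in Taylor's formula at $E-i\eta_0$, with a remainder $O(\eta_0^{2p})$. This proves Theorem~\ref{thm:res}.
\end{proof}

Two observations are used in both of the remaining proofs. First, $G$ is holomorphic in each coupling near the closed upper half-plane, and $\|G\|\le\eta^{-1}$ when all $\Im\omega_j\ge0$. Second, $\mu=q\rho+(1-q)\mu'$, where $q>0$, $\rho$ is a compactly supported probability density of bounded variation, and $\mu'$ is a compactly supported law. Under (D2) we take $q=1$. We sample accordingly, and call a site \emph{regular} if its coupling is drawn from $\rho$.

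\subsection{Proof of Lemma~\ref{lem:short}}

\textit{Step} 1. Let $h$ be holomorphic near the closed upper half-plane. Integration by parts against the primitive of $h$ that vanishes at $i$ gives
\[
\int h\rho=\int d\rho(x)\int_0^1h\big(x+t(i-x)\big)(i-x)\,dt\eqqcolon\int h\,d\mathfrak m.
\]
Here $\mathfrak m$ is a finite complex measure with compact support in the closed upper half-plane, and $|\mathfrak m|(\{\Im v<y\})\le Cy$.

\textit{Step} 2. Put $\delta'=\delta/(4k)$ and $J=\lceil(k+1)/\delta'\rceil$. Let $r_0=\lceil(C_1L)^{1/d}\rceil$ under (D1), with $C_1$ large, and let $r_0=J$ under (D2). A lattice cube of side $r_0$ contains fewer than $J$ regular sites with probability at most $J(1-q)^{\lfloor r_0^d/J\rfloor}\le\eta^{k+1}$.

We shall apply Proposition~\ref{prop:ucp} to the union $U$ of the unit cubes at $a_0,\dots,a_k$, with $r=dr_0$, $\tau=\eta^2$ and $w=Cr\log r\log L$. Its constant satisfies $\Gamma(r)=\eta^{-o(1)}$. Under (D1), this holds because $4/(3d)<1$.

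Tile space by lattice cubes of side $r_0$. At most $(\log L)^{3d}$ of them meet $U^{(w)}$. The event that one of these has fewer than $J$ regular sites contributes at most $1$ to $\|\E\Pi_{\mathbf a}\|$. Off this event, choose $J$ regular sites in each of these cubes, and replace their law $\rho$ by $\mathfrak m$. This does not change the average. The resulting product measure has total variation at most $\exp(C(\log L)^{3d})=\eta^{-o(1)}$.

\textit{Step} 3. Let $F$ be the set of chosen sites with $\Im\omega_j\ge\eta^{\delta'}$. The configurations in which $F$ misses one of the cubes have total variation at most $\eta^{\delta'J-o(1)}\le\eta^k$. They too contribute at most $1$. For any other configuration, let $\psi=Gf$, where $\|f\|=1$ and $f$ is supported in $U$. Then
\[
\eta^{\delta'}\sum_{j\in F}\int u_j|\psi|^2\le\Im\langle\psi,f\rangle\le\|\one_U\psi\|.
\]
Proposition~\ref{prop:ucp} gives $\|\one_U\psi\|^2\le\Gamma(r)(\eta^{-\delta'}\|\one_U\psi\|+2)$. Hence $\|\one_UG\one_U\|\le\eta^{-2\delta'}$ and $\|\Pi_{\mathbf a}\|\le\eta^{-\delta/2}$. Altogether, $\|\E\Pi_{\mathbf a}\|\le2+\eta^{-\delta/2-o(1)}\le\eta^{-\delta}$. \qed

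\subsection{Proof of Lemma~\ref{lem:long}}

We use two large integers that do not depend on $\eta$. The integer $m$ is fixed in Step 4, and then $M$ is fixed in Step 6. Put
\[
\gamma=\eta^{\delta/2},\qquad w=\lceil L^{1/(4d)}\rceil,\qquad s=w^{-1/2},\qquad\ell=Mw,\qquad R=\ell\lceil4L\rceil.
\]
For small $\eta$, we have $\ell^d\le\sqrt L$ and $R\le L^2$.

\medskip
\textit{Step} 1 (cells and blocks). Let $n_*=\lfloor\eta^{-\delta}/(4R)\rfloor$. For $c\in\Z^d$ with $|c|\le n_*$, define the \emph{cell} $Q_c=a_{i-1}+Rc+[0,R)^d$. Let $Q_c^+$ be the concentric cube of side $3R$. All these cubes lie in the box of \eqref{eq:setting}, and none meets the unit cube at $a_i$.

A \emph{block} of the cell $c$ is a pair $b=(c,B_b)$, where $B_b\subset Q_c^+$ is a half-open cube of side $\ell$ with corners in $a_{i-1}+w\Z^d$. There are at most $\eta^{-d}$ blocks, and each site lies in at most $(3M)^d$ of them. Set
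\[
\gamma_b=\gamma\,2^{-\dist_\infty(B_b,Q_c)/\ell}.
\]
Let $U_b$ and $B_b^\circ$ consist of the points at distance at least $2w$ and $3w$, respectively, from the complement of $B_b$. Choose a Lipschitz function $0\le\zeta_b\le1$ that equals $1$ on $B_b^\circ$, vanishes outside $U_b$, and satisfies $|\nabla\zeta_b|\le1/w$.

For every $x$, the following holds with sums over the blocks of any one cell:
\begin{equation}\label{eq:overlap}
\sum_{b:\,x\in B_b^{(w)}\setminus B_b^\circ}\gamma_b\le\frac{C_d}M\sum_{b:\,x\in B_b^\circ}\gamma_b+C\eta^2.
\end{equation}
Here $C_d$ depends only on $d$. Indeed, at most $(M+3)^d$ grid cubes $B$ satisfy $x\in B^{(w)}$, and at least $(M-6)^d$ satisfy $x\in B^\circ$. Their values of $\gamma_b$ differ by a factor of at most $4$. This proves \eqref{eq:overlap} if all grid cubes containing $x$ lie in $Q_c^+$. Otherwise $\dist_\infty(x,Q_c)\ge R-\ell$, and each term on the left is at most $2^{3-R/\ell}\le\eta^2$.

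\medskip
\textit{Step} 2 (extracting block shifts). Let $\nu_b$ be the probability measure on $[-s,s]$ with density
\[
\frac1{Z_b}\,\frac{\gamma_b}{\pi(x^2+\gamma_b^2)}\Big(1-\frac{x^2}{s^2}\Big)^m.
\]
Since $\gamma/s\to0$, we have $Z_b\to1$ uniformly in $b$. Let $\lambda_h$ be the uniform law on $[-h,h]$. Put
\[
\vartheta=L^{-3d},\qquad n_0=\ell^d,\qquad\beta=(1-\vartheta)\lambda_{(1+\vartheta)s}+\vartheta\lambda_{2s}.
\]
Let $\pi_b$ be the law of $(Y'_{b,j}+\xi_b)_{j\in B_b\cap\Z^d}$, where $Y'_{b,j}\sim\lambda_s$ and $\xi_b\sim\nu_b$ are independent. Distinguishing whether $|\xi_b|\le\vartheta s$, we get
\[
\pi_b\le(1+\vartheta)^{n_0}\lambda_{(1+\vartheta)s}^{\otimes n_0}+\frac{2^{n_0}\gamma}{\vartheta s}\lambda_{2s}^{\otimes n_0},
\qquad\text{while}\qquad
\beta^{\otimes n_0}\ge(1-\vartheta)^{n_0}\lambda_{(1+\vartheta)s}^{\otimes n_0}+\vartheta^{n_0}\lambda_{2s}^{\otimes n_0}.
\]
Since $(2/\vartheta)^{n_0}/(\vartheta s)=\eta^{-o(1)}$, it follows that
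\begin{equation}\label{eq:dom}
\beta^{\otimes n_0}\ge(1-2n_0\vartheta)\pi_b.
\end{equation}
Next let $\rho_-(x)$ be the essential infimum of $\rho$ within distance $2(3M)^ds$ of $x$. Bounded variation gives $\int\rho_-\ge1-Cs$. Moreover, $\rho_-*\beta^{*l}\le\rho$ for $0\le l\le(3M)^d$.

We may therefore generate the couplings as follows, using independent choices throughout. Each regular site is declared \emph{free} with probability $\int\rho_-$. At a free site,
\[
\omega_j=\omega_j^0+\sum_{b:\,j\in B_b}Y_{b,j},
\]
where $\omega_j^0$ has density proportional to $\rho_-$ and $Y_{b,j}\sim\beta$. At the other sites, $\omega_j$ is drawn from the remaining part of $\mu$. By \eqref{eq:dom}, each block can be declared \emph{successful} with probability $1-2n_0\vartheta$, in which case $Y_{b,j}=Y'_{b,j}+\xi_b$ for all $j\in B_b$.

\medskip
\textit{Step} 3 (good cells). Let $r=(C_2\log L)^{1/d}$ under (D1) and $r=C_2$ under (D2), with $C_2$ large. In both cases, the constant of Proposition~\ref{prop:ucp} satisfies
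\begin{equation}\label{eq:Gamma}
\Gamma(r)=L^{o(1)}.
\end{equation}
Call a cell \emph{good} if all its blocks are successful, every point of $Q_c^+$ is within distance $r$ of a free site, and $Q_c^+$ meets none of the unit cubes at $a_0,\dots,a_k$. The first condition fails with probability at most $CR^d\vartheta=o(1)$. The second fails with probability at most $CR^d(1-q/2)^{cr^d}$ under (D1), and at most $CR^d(Cs)^{cr^d}$ under (D2). Both bounds are $o(1)$. The third condition excludes a bounded number of cells.

Let $d_*(x)$ be the infimum, over paths from the unit cube at $a_{i-1}$ to $x$, of the length spent in good cells. We claim that, outside an event of probability at most $e^{-cn_*}$,
\begin{equation}\label{eq:peierls}
d_*\ge c\eta^{-\delta}\quad\text{on the unit cube at }a_i.
\end{equation}
Call a cell \emph{safe} if it and all its neighbors, including diagonal ones, are good. These events have finite range dependence. With boundedly many exceptions, they have probability $1-o(1)$. There are at most $3^{dn'}$ self-avoiding sequences of $n'=\lfloor n_*/2\rfloor$ neighboring cells that start at $Q_0$. By a union bound, with probability at least $1-e^{-n'}$, each of them contains at least $n'/2$ safe cells. A path to the cube at $a_i$ visits all cells of some such sequence. A fixed fraction of the safe ones have disjoint cubes $Q_c^+$, and the path spends length at least $R$ in each of these cubes. This proves the claim.

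The exceptional event contributes at most $\eta^{-k}e^{-cn_*}$, which is negligible. From now on we assume \eqref{eq:peierls}, and $b$ ranges only over blocks of good cells. We condition on everything except the variables $\xi_b$ of these blocks. They are still independent with laws $\nu_b$, and
\[
H=D^2+V'+\sum_b\xi_bW_b,\qquad W_b=\sum_{j\in B_b\text{ free}}u_j,
\]
where $V'$ is real and uniformly bounded. Let $W$ be the sum of $u_j$ over all free sites. Then $0\le W_b\le W\one_{B_b^{(w)}}$, and $W_b=W$ on $B_b^\circ$. So \eqref{eq:overlap} gives
\begin{equation}\label{eq:rim}
\sum_b(1-\zeta_b)\gamma_bW_b\le\frac{C_d}M\sum_b\gamma_bW_b+C\eta^2.
\end{equation}

\medskip
\textit{Step} 4 (reduction to two-point measures). Deform $[-s,s]$ to the upper semicircle, crossing the pole at $i\gamma_b$. For $h$ holomorphic near the closed upper half-plane, this gives
\[
\int h\,d\nu_b=\int_0^\pi\Big[(1-\kappa_b(\alpha))\,h(i\gamma_b)+\kappa_b(\alpha)\,h(se^{i\alpha})\Big]\frac{d\alpha}\pi,
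\qquad|\kappa_b(\alpha)|\le C_m\frac{\gamma_b}s\sin^m\alpha.
\]
The coefficient of $h(i\gamma_b)$ is identified by taking $h=1$. Replace $\kappa_b(\alpha)$ by $0$ whenever $s\sin\alpha<2\gamma_b$. This changes $\nu_b$ by a complex measure on the closed upper half-plane of total variation at most $C(\gamma/s)^{m+1}$. For $m$ large in terms of $d,k,K,\delta$, the average of $\Pi_{\mathbf a}$ therefore changes by at most
\[
C\eta^{-k-d}(\gamma/s)^{m+1}\le\eta^{K+1}.
\]
We fix such an $m$.

It now suffices to bound the average for each fixed choice of the angles. In this average,
\[
\xi_b=i\gamma_b+v_b\sigma_b,
\]
where $\sigma_b$ takes the values $0$ and $1$ with complex weights $1-\kappa_b$ and $\kappa_b$. Here $v_b=se^{i\alpha_b}-i\gamma_b$, except that we put $v_b=is$ if $\kappa_b$ was replaced by $0$. With $C_*=2C_m$, we have
\begin{equation}\label{eq:p}
|v_b|\le2s,\qquad 0<y_b\coloneqq\Im v_b\le s,\qquad|\kappa_b|\le p_b\coloneqq\frac{C_*\gamma_by_b}{s^2}\le\frac{C_*\gamma_b}s=o(1).
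\end{equation}

\medskip
\textit{Step} 5 (a metric depending on the position). On functions of $\sigma_b\in\{0,1\}$, take the inner product with squared norm $|\psi(0)|^2+p_b|\psi(1)|^2$. Multiplication by $\sigma_b$ is then an orthogonal projection $P_b$. Define a self-adjoint operator $S_b$ by
\[
\langle\psi,(1+S_b)\psi\rangle=|(1-\kappa_b)\psi(0)+\kappa_b\psi(1)|^2+p_b|\psi(1)-\psi(0)|^2.
\]
In the orthonormal coordinates $(\psi(0),\sqrt{p_b}\,\psi(1))$, the diagonal entries of $S_b$ are $O(p_b)$ and the off-diagonal entries are $O(\sqrt{p_b})$, with absolute constants.

Let $\cK$ be the tensor product of these spaces, that is, the space of functions of $\sigma=(\sigma_b)$. We keep $\langle\cdot,\cdot\rangle$ for the product inner product, but we equip $\cK$ with the Hilbert norm
\[
|\Psi|^2=\Big\langle\Psi,\bigotimes_b(1+S_b)\,\Psi\Big\rangle.
\]
For this norm, the constant function $1$ and the functional that averages with the complex weights both have norm one. Let $\bG$ act on $L^2(X;\cK)$ by applying, for each $\sigma$, the resolvent with $\xi_b=i\gamma_b+v_b\sigma_b$. The average that we must bound has norm at most
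\begin{equation}\label{eq:product}
\prod_{l=1}^k\|\chi_{a_{l-1}}\bG\chi_{a_l}\|.
\end{equation}

Define
\[
\bM(x)=\bigotimes_b\big(1+(1-\zeta_b(x))S_b\big),
\]
and let $\bM_b(x)$ be the same product with the factor $b$ replaced by $1$. Each differs from $\bigotimes(1+S_b)$ in boundedly many factors. So each defines a norm equal to $(1+o(1))|\cdot|$. In particular, $|P_b\Psi|\le2|\Psi|$. We have $\bM=\bM_b(1+(1-\zeta_b)S_b)$, and $\bM_b$ commutes with $P_b$ and $S_b$. Since $s\sqrt{p_b}=\sqrt{C_*\gamma_by_b}$, it follows that
\begin{align}
\Im\langle\Psi,\bM(i\gamma_b+v_bP_b)\Psi\rangle
&\ge\tfrac12\gamma_b|\Psi|^2+\tfrac12y_b|P_b\Psi|^2-C(1-\zeta_b)s\sqrt{p_b}\,|\Psi||P_b\Psi|\notag\\
&\ge\tfrac14\big(\gamma_b|\Psi|^2+y_b|P_b\Psi|^2\big)-C_3(1-\zeta_b)\gamma_b|\Psi|^2.\label{eq:gain}
\end{align}
The constant $C_3$ depends only on $C_*$, and so it does not depend on $M$. Also, $\nabla\bM=-\sum_b(\nabla\zeta_b)\bM_bS_b$. By the bounds on the entries of $S_b$ and \eqref{eq:p}, each partial derivative satisfies
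\begin{align}
|\langle\Psi,(\partial\bM)(x)\Phi\rangle|
&\le\frac Cw\sum_{b:\,x\in U_b}\Big(p_b|\Psi||\Phi|+\sqrt{p_b}\big(|P_b\Psi||\Phi|+|\Psi||P_b\Phi|\big)\Big)\notag\\
&\le\frac C{ws}\sum_{b:\,x\in U_b}\Big(\gamma_b(|\Psi|^2+|\Phi|^2)+y_b(|P_b\Psi|^2+|P_b\Phi|^2)\Big).\label{eq:grad}
\end{align}

\medskip
\textit{Step} 6 (the weighted estimate). Let $\varphi$ be either $0$ or $-\min\{\gamma d_*/L,\eta^{-\delta/4}\}$. Then $|\nabla\varphi|\le\gamma/L$, and $\nabla\varphi=0$ almost everywhere outside the good cells. Let $f\in L^2(X;\cK)$ be supported in one of the unit cubes at $a_0,\dots,a_k$. Then $\Psi=\bG f$ solves
\begin{equation}\label{eq:pde}
\Big(D^2+V'-E+i\eta+\sum_bW_b(i\gamma_b+v_bP_b)\Big)\Psi=f.
\end{equation}
Write $\mathsf e(\Psi)=|\Psi|^2+|D\Psi|^2$ and $\cN=\int e^{2\varphi}|\Psi|^2$, and put
\[
\cD=\sum_b\int e^{2\varphi}W_b\big(\gamma_b|\Psi|^2+y_b|P_b\Psi|^2\big),\qquad
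\cE=\sum_b\int_{U_b}e^{2\varphi}\big(\gamma_b\mathsf e(\Psi)+y_b\mathsf e(P_b\Psi)\big).
\]
Pair \eqref{eq:pde} with $e^{2\varphi}\bM\Psi$ and take imaginary parts. The kinetic term gives
\[
\Im\int\big\langle-i\nabla(e^{2\varphi}\bM)\,\Psi,D\Psi\big\rangle.
\]
By \eqref{eq:grad}, the part containing $\nabla\bM$ is at most $C\cE/(ws)$ in modulus. The part containing $\nabla\varphi$ is at most $C\cE/L$, because the sets $U_b$ with $\gamma_b=\gamma$ cover the good cells. For the potential term we use \eqref{eq:gain} and \eqref{eq:rim}. We obtain
\begin{equation}\label{eq:energy}
\frac\eta2\cN+\frac14\cD\le2\cN^{1/2}\|e^\varphi f\|+\frac{C_3C_d}M\cD+C\eta^2\cN+C\Big(\frac1{ws}+\frac1L\Big)\cE.
\end{equation}
We fix $M$ large, with $M\ge8C_3C_d$.

Each $P_b$ commutes with the operator in \eqref{eq:pde}, and $f=0$ on $B_b$. Hence $\Phi=\Psi$ and $\Phi=P_b\Psi$ both satisfy $|D^2\Phi|\le K_0|\Phi|$ on $B_b$, with $K_0$ independent of $\eta$. Apply Proposition~\ref{prop:ucp} to each of them, with $U=U_b$, $\tau=\eta^2$, and $F$ the set of free sites. Its hypothesis on $w$ holds, since $w$ is a positive power of $L$. As $\varphi$ varies by at most $1$ on a block, we get
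\[
\cE\le C\Gamma(r)(\cD+\eta^2\cN).
\]
By \eqref{eq:Gamma} and $ws\ge L^{1/(8d)}$, the last three terms of \eqref{eq:energy} can be absorbed on the left. Therefore
\[
\|e^\varphi\bG f\|\le8\eta^{-1}\|e^\varphi f\|.
\]
With $\varphi=0$, every factor in \eqref{eq:product} is at most $8/\eta$. The other weight vanishes on the cube at $a_{i-1}$, and by \eqref{eq:peierls} it equals $-\eta^{-\delta/4}$ on the cube at $a_i$. Thus \eqref{eq:product} is at most $(8/\eta)^k\exp(-\eta^{-\delta/4})$. Together with the errors from Steps 3 and 4, this proves the lemma. \qed

\section{Proof of the moderate deviation principle}\label{sec:mdp}

In this section we assume (D1), fix $E$, and write $\theta=\theta_n$. Let $h$ be a smooth probability density supported in $[-1,1]$. For $|E_n-E|\le\theta^2$, put $h_n(x)=\theta^{-2}h((x-E_n)/\theta^2)$. For a Schr\"odinger operator $K$ on the torus, let $\mathsf n(x;K)$ count its eigenvalues in $(-\infty,x]$. Define the smoothed count
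\[
F(K)=\int\mathsf n(x;K)h_n(x)\,dx.
\]
For a bounded real potential $\phi$,
\begin{equation}\label{eq:deriv}
\frac d{dv}F(K+v\phi)=-\tr\big(\phi\,h_n(K+v\phi)\big).
\end{equation}
We write $F=F(\omega)$ for $F(H_n)$.

Let $\cB=\{j\in\Z^d:|j|\le\theta^{-1/(2d)}\}$, a box of radius at most $n^{1/4}$. Let $\E_S$ denote integration over the couplings in $S$. Take $g\in C_c^\infty$ equal to $1$ near $E$, and write
\begin{equation}\label{eq:fourier}
h_n(x)=g(x)\int\hat h_n(t)e^{itx}\,dt.
\end{equation}
Then $|\hat h_n|\le1$, $\hat h_n(t)\to e^{-itE}/(2\pi)$, and $\int_{|t|>\theta^{-3}}|\hat h_n|\to0$.

Let $\cL$ be a fixed coset of $p\Z^d$, for some integer $p\ge1$. After a translation and a dilation, the couplings in $\cL\cap\cB$ define an operator of the form \eqref{eq:setting} with $R_0\ge c\theta^{-1/(2d)}$. No covering condition was assumed, so Proposition~\ref{prop:main}(ii) applies with $\epsilon=1/(8d)$. For fixed bounded $\phi$ with compact support, it gives
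\begin{equation}\label{eq:decay}
\big|\E_{\cL\cap\cB}\tr\big(\phi\,g(H_n)e^{itH_n}\big)\big|\le C_{\cL}(1+|t|)^{-2},\qquad|t|\le\theta^{-3}.
\end{equation}
In particular,
\begin{equation}\label{eq:wegner}
\big|\E_{\cB}\tr\big(\phi\,h_n(H_n)\big)\big|\le C.
\end{equation}
Both bounds are uniform in the other couplings. They remain valid if a uniformly bounded deterministic potential is added to $H_n$.

\begin{proposition}\label{prop:mgf}
There is $\sigma^2(E)$, independent of the sequences $\theta_n$ and $E_n$, such that \eqref{eq:mgf} holds with $F-\E F$ in place of $\overline N_n(E)$. It is positive if $N'(E)>0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:mgf}]
Let $F^\pm$ correspond to $E_n=E\pm\theta^2$. Then $F^-\le N_n(E)\le F^+$. The derivative of $F$ with respect to $E_n$ is $\tr h_n(H_n)$. So \eqref{eq:wegner} and translation invariance give $\E(F^+-F^-)\le C\theta^2n^d$. The logarithm in \eqref{eq:mgf} therefore lies between the corresponding quantities for $F^-$ and $F^+$, up to an error $O(\theta^3n^d)$. Proposition~\ref{prop:mgf} completes the proof.
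\end{proof}

\subsection{The effect of one coupling}
Let $J$ be the convex hull of $\supp\mu$. Let $\Xi$ be the oscillation of $F$ as $\omega_0$ ranges over $J$.

\begin{lemma}\label{lem:osc}
Uniformly in the couplings, $\Xi\le C\theta^{-1/4}$ and $\E_{\cB}\Xi^2\le C$.
\end{lemma}

\begin{proof}
Let $\one_l$ be the indicator of $[-l,l]^d$. Choose $c$ and $l$ with $|J|u\le c\one_l$, and put $K=H_n+c\one_l$. By monotonicity, $\Xi\le F(K-2c\one_l)-F(K)$. Apply Proposition~\ref{prop:rank} $4d$ times, and then use \eqref{eq:deriv}. For all large integers $m$, with $\phi=\one_{l+4d}$, we get
\[
\Xi\le4dm+\int_0^{Cm^{-8}}\tr\big(\phi\,h_n(K-v\phi)\big)\,dv.
\]
By \eqref{eq:standard}, the integrand is at most $C\theta^{-2}$. The choice $m=\lceil\theta^{-1/4}\rceil$ gives the first claim. By \eqref{eq:wegner}, $\E_{\cB}(\Xi-4dm)_+\le Cm^{-8}$ for all large $m$, which gives the second.
\end{proof}

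Write $\omega^v$ for $\omega$ with $\omega_0$ replaced by $v$. We give $J^{\Z^d}$ the product topology, for which it is compact.

\begin{lemma}[Stabilization]\label{lem:stab}
Let $\cL$ be a coset of $p\Z^d$ with $0\notin\cL$. There is a continuous function $T_{\cL}\ge0$ on $J^{\Z^d}$, independent of $\theta_n$ and $E_n$, such that
\[
\E_{\cL\cap\cB}\big[F(\omega^v)-F(\omega^{v'})\big]\longrightarrow-\int_{v'}^vT_{\cL}(\omega^x)\,dx
\]
uniformly in $\omega$ and $v,v'\in J$.
\end{lemma}

\begin{proof}
Fix $f\in C_c^\infty(\R)$ and a cutoff $\zeta$. Identify the torus with a cube centered at the origin. If $\omega^{(n)}\to\omega$, then $H_n(\omega^{(n)})$ converges to $H(\omega)$ on the core $C_c^\infty(\R^d)$. Hence $\zeta f(H_n(\omega^{(n)}))\zeta$ converges strongly to $\zeta f(H(\omega))\zeta$. By \eqref{eq:tail}, the traces against $u$ converge too. The same argument applies to $H(\omega^{(n)})$. By compactness, $\tr(uf(H_n))\to\tr(uf(H))$ uniformly in $\omega$, and the limit is continuous.

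Now \eqref{eq:fourier}, \eqref{eq:decay} and dominated convergence give, uniformly in $\omega$,
\begin{equation}\label{eq:T}
\E_{\cL\cap\cB}\tr\big(u\,h_n(H_n)\big)\longrightarrow T_{\cL}(\omega)\coloneqq\frac1{2\pi}\int e^{-itE}\,\E_{\cL}\tr\big(u\,g(H)e^{itH}\big)\,dt.
\end{equation}
The limit is continuous and nonnegative. The lemma follows from \eqref{eq:deriv}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:mgf}}

\textit{Step} 1. Fix $\lambda\ne0$ and let $0<|t|\le|\lambda|\theta$. Let $\omega'$ be an independent copy of $\omega$. Let $\E^t$ be the expectation for $(\omega,\omega')$ tilted by the density $e^{tF(\omega)}/\E e^{tF}$. Then
\[
\frac d{dt}\log\E e^{t(F-\E F)}=\E^t[F(\omega)-F(\omega')].
\]
It suffices to show that the right side, divided by $tn^d$, converges to a constant $\sigma^2(E)$ uniformly in $t$.

Fix an integer $p\ge2$. Order $\Lambda_n$ by listing first the sites of $p\Z^d$, and then the other sites lexicographically. Let $\omega^{<j}$ be $\omega$ with the coordinates preceding $j$ taken from $\omega'$. For a configuration $\tilde\omega$, let $\partial_j(\tilde\omega)$ be $F(\tilde\omega)$ minus the value of $F$ after replacing $\tilde\omega_j$ by $\omega_j'$. Then
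\[
F(\omega)-F(\omega')=\sum_{j\in\Lambda_n}\partial_j(\omega^{<j}).
\]
Exchanging $\omega_j$ and $\omega'_j$ preserves the untilted law and changes the sign of $\partial_j(\omega^{<j})$. Therefore
\[
\E^t\partial_j(\omega^{<j})=\tfrac12\E^t\big[\partial_j(\omega^{<j})\big(1-e^{-t\partial_j(\omega)}\big)\big].
\]
By Lemma~\ref{lem:osc}, changing all couplings in $j+\cB$ changes $tF$ by at most $C\theta\cdot\theta^{-1/2}\cdot\theta^{-1/4}=o(1)$. So, given $(\omega,\omega')$ outside $j+\cB$, the tilted law has density $1+o(1)$ with respect to the product law. The second moment bound of Lemma~\ref{lem:osc} now gives
\begin{equation}\label{eq:local}
\frac1t\E^t\partial_j(\omega^{<j})=\frac12\E^t[X_j]+o(1),\qquad X_j\coloneqq\E_{j+\cB}\big[\partial_j(\omega^{<j})\,\partial_j(\omega)\big].
\end{equation}
Here $\E_{j+\cB}$ integrates both $\omega$ and $\omega'$ under the product law. The same lemma gives $|X_j|\le C$, with $C$ independent of $p$.

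\medskip
\textit{Step} 2. Let $j\notin p\Z^d$ and $j+\cB\subset\Lambda_n$. We claim that $X_j$ converges, uniformly in $j$ and in the outside couplings, to a constant $c_p(j)$ that depends only on $j$ modulo $p$.

Translate $j$ to the origin, and let $\cL=p\Z^d-j$. The factor $\partial_j(\omega)$ does not depend on the values of $\omega'$ on $\cL\cap\cB$. Integrate these first. By Lemma~\ref{lem:stab}, the other factor becomes $Y(\omega,\omega')+o(1)$. Here $Y$ is a continuous function determined by $j$ modulo $p$; by uniform continuity, the order of the sites outside $\cB$ affects only the error.

Given $\epsilon'>0$, approximate $Y$ uniformly within $\epsilon'$ by a continuous function $Y'$ of finitely many coordinates. This changes $X_j$ by at most $C\epsilon'$. Choose a coset $\cL'$ of a sparser sublattice that avoids these coordinates and the origin. Integrate $\omega$ over $\cL'\cap\cB$. By Lemma~\ref{lem:stab} again, the factor $\partial_j(\omega)$ becomes $Y''(\omega,\omega')+o(1)$, with $Y''$ continuous. Finally, $\E_{\cB}[Y'Y'']\to\E[Y'Y'']$ uniformly, by uniform continuity. Since $\epsilon'$ is arbitrary, the claim follows.

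The claim covers all but $(p^{-d}+o(1))n^d$ sites. Let $\sigma_p^2=\frac12p^{-d}\sum_jc_p(j)$, where the sum runs over the nonzero residues. Summing \eqref{eq:local} gives
\[
\limsup_{n\to\infty}\ \sup_t\Big|\frac{\E^t[F(\omega)-F(\omega')]}{tn^d}-\sigma_p^2\Big|\le Cp^{-d}.
\]
Thus $\sigma_p^2$ converges as $p\to\infty$, and its limit $\sigma^2(E)$ has the required property. It is nonnegative by Jensen's inequality.

\medskip
\textit{Step} 3. Suppose that $N'(E)>0$, and take $\theta=n^{-d/2}$. Convergence of the exponential moments gives $n^{-d}\Var F\to\sigma^2(E)$. The variables $\E[F\mid\omega_j]-\E F$ are projections of $F$ onto orthogonal subspaces, so $n^{-d}\Var F\ge\Var\E[F\mid\omega_0]$. Fix $\cL$ as in Lemma~\ref{lem:stab}, and put $\bar T(x)=\E T_{\cL}(\omega^x)$. That lemma gives
\begin{equation}\label{eq:lower}
\sigma^2(E)\ge\Var\Big(\int_{\min J}^{\omega_0}\bar T(x)\,dx\Big).
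\end{equation}
By \cite[Theorem 2.2]{NTTV}, every eigenfunction $\psi$ of $H_n$ with eigenvalue at most $E+1$ satisfies $\sum_j\int u_j|\psi|^2\ge c\|\psi\|^2$, with $c>0$ independent of $n$ and $\omega$. We combine this with translation invariance, \eqref{eq:T}, and the analogue of \eqref{eq:T} for $\chi_0$:
\[
\int\bar T\,d\mu=\lim_n\E\tr\big(u\,h_n(H_n)\big)\ge c\lim_n\E\tr\big(\chi_0h_n(H_n)\big)=cN'(E)>0.
\]
Since $\bar T$ is continuous and nonnegative, $\int_J\bar T(x)\,dx>0$. Both endpoints of $J$ belong to $\supp\mu$, so the variance in \eqref{eq:lower} is positive. \qed

\appendix
\section{Technical tools}\label{sec:tools}

We first prove a unique continuation estimate for vector-valued functions. It rests on the following Carleman estimate \cite[Proposition 3.2]{NTTV}, which refines one in \cite{BK}. For $\varrho>0$, there is a weight $\varpi$ with $|x|/(e\varrho)\le\varpi(x)\le|x|/\varrho$ on $B(0,\varrho)$ such that
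\begin{equation}\label{eq:carleman}
\int\big(\alpha\varrho^2\varpi^{1-2\alpha}|\nabla f|^2+\alpha^3\varpi^{-1-2\alpha}|f|^2\big)\le C\varrho^4\int\varpi^{2-2\alpha}|\Delta f|^2
\end{equation}
for all $\alpha\ge C$ and all $f\in H^2$ compactly supported in $B(0,\varrho)\setminus\{0\}$. Here $C$ depends only on $d$. By summing over coordinates, \eqref{eq:carleman} holds for Hilbert space valued $f$ with the same constant.

\begin{proposition}\label{prop:ucp}
Given $K_0$, there is $C$, depending only on $K_0$, $d$, $u$ and $\|\nabla A\|_\infty$, with the following property. Let $r\ge2$, $0<\tau<e^{-3}$ and $w\ge Cr\log r\,\log\log(1/\tau)$. Let $U\subset\R^d$ be bounded, and suppose that every point of $U^{(w)}$ is within distance $r$ of a set $F\subset\Z^d$. Let $\Psi\in H^2_{\mathrm{loc}}$ take values in a finite-dimensional Hilbert space and satisfy $|D^2\Psi|\le K_0|\Psi|+g$ on $U^{(w)}$. Then
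\[
\int_U(|\Psi|^2+|D\Psi|^2)\le\Gamma(r)\Big(\sum_{j\in F\cap U^{(w)}}\int u_j|\Psi|^2+\int_{U^{(w)}}(g^2+\tau|\Psi|^2)\Big),
\]
where $\Gamma(r)=\exp(Cr^\kappa\log^2r)$, with $\kappa=4/3$ if $A=0$ and $\kappa=4$ in general.
\end{proposition}

\begin{proof}
\textit{Step} 1. Let $j\in F$ and $B(j,12r)\subset U^{(w)}$. Translate $j$ to $0$, and remove $A(0)$ by a gauge transformation. On this ball $|A|\le Cr$, so
\[
|\Delta\Psi|\le Cr|\nabla\Psi|+Cr^2|\Psi|+g.
\]
If $A=0$, we have instead $|\Delta\Psi|\le K_0|\Psi|+g$. Apply \eqref{eq:carleman} with $\varrho=12r$ to $f=\zeta\Psi$. Here $\zeta=1$ for $\delta_0/2\le|x|\le6r$, and $\zeta$ is supported in $\delta_0/4\le|x|\le7r$. For $\alpha\ge\alpha_0\coloneqq C_4r^\kappa$, the terms in $f$ and $\nabla f$ are absorbed on the left. The terms containing derivatives of $\zeta$ are estimated by \eqref{eq:cacc}.

We have $\varpi\le1/12$ on $B(0,r)$, $\varpi\ge1/6$ for $|x|\ge6r$, and $\varpi\ge c/r$ on $\supp\zeta$. It follows that
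\begin{equation}\label{eq:three}
\int_{B(j,r)}|\Psi|^2\le r^{C\alpha}\Big(\int u_j|\Psi|^2+\int_{B(j,12r)}g^2\Big)+Cr^C4^{-\alpha}\int_{B(j,12r)}|\Psi|^2.
\end{equation}

\textit{Step} 2. Let $S$ be the bracket in the statement; we may assume that $S>0$. For $0\le l\le l_*\coloneqq\lfloor(w-1)/(13r)\rfloor$, put $U_l=U^{(1+13rl)}$ and $x_l=\max\{1,S^{-1}\int_{U_l}|\Psi|^2\}$. Sum \eqref{eq:three} over the sites of $F$ within distance $r$ of $U_l$. The small balls cover $U_l$. The large balls lie in $U_{l+1}$ and overlap at most $Cr^d$ times. If $C_4$ is large, we get
\[
x_l\le r^{C_5\alpha}+e^{-\alpha}x_{l+1}\qquad\text{for all }\alpha\ge\alpha_0,
\]
where we may take $C_5\ge2$. Choose $\alpha=\alpha_0+t\log x_{l+1}$ with $t=1/(2C_5\log r)\le1/2$. Then $x_l\le2r^{C_5\alpha_0}x_{l+1}^{1-t}$. Since $x_{l_*}\le1/\tau$, iteration and the hypothesis on $w$ give
\[
\log x_0\le t^{-1}\log(2r^{C_5\alpha_0})+e^{-tl_*}\log(1/\tau)\le Cr^\kappa\log^2r.
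\]
This bounds $\int_{U^{(1)}}|\Psi|^2$. The gradient term on $U$ is then bounded by \eqref{eq:cacc}.
\end{proof}

The second estimate trades a local perturbation for one of finite rank and a much smaller local one. Recall that $\one_l$ is the indicator of $[-l,l]^d$.

\begin{proposition}\label{prop:rank}
Let $K=-\Delta+V$ on a torus of side greater than $2l+2$. Let $\|V\|_\infty\le C_0$, $x\le C_0$ and $0<c\le C_0$. There is $C=C(C_0,l,d)$ such that, for all integers $m\ge C$,
\[
\mathsf n(x;K-c\one_l)\le m+\mathsf n\big(x;K-Ccm^{-2/d}\one_{l+1}\big).
\]
\end{proposition}

\begin{proof}
Take a smooth $\zeta$ with $\one_l\le\zeta\le\one_{l+1}$. Suppose that $\zeta\psi$ is orthogonal to the first $m$ Dirichlet eigenfunctions of $[-l-1,l+1]^d$. Then $c\|\one_l\psi\|^2\le a\|\nabla(\zeta\psi)\|^2$, where $a=C'cm^{-2/d}\le1/2$. Let $\mathfrak q$ be the quadratic form of $K-x$, and put $\zeta_1=(1-a\zeta^2)^{1/2}$. The IMS localization formula gives
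\begin{align*}
\mathfrak q(\psi)&=\mathfrak q(\zeta_1\psi)+a\,\mathfrak q(\zeta\psi)-\int\big(|\nabla\zeta_1|^2+a|\nabla\zeta|^2\big)|\psi|^2\\
&\ge\mathfrak q(\zeta_1\psi)+a\|\nabla(\zeta\psi)\|^2-Ca\|\one_{l+1}\zeta_1\psi\|^2.
\end{align*}
Hence, on a subspace of codimension at most $m$,
\[
\mathfrak q(\psi)-c\|\one_l\psi\|^2\ge\mathfrak q(\zeta_1\psi)-Ca\|\one_{l+1}\zeta_1\psi\|^2.
\]
Multiplication by $\zeta_1$ is injective, so the min--max principle gives the claim.
\end{proof}

\end{document}
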